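\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem*{known}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\E}{\mathbf E}\newcommand{\G}{\mathbb G}\newcommand{\Sm}{\mathbb S}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}\newcommand{\D}{\mathbb D}
\newcommand{\cO}{\mathcal O}\newcommand{\X}{\mathcal X}\newcommand{\cH}{\mathcal H}
\newcommand{\pic}{\mathfrak{pic}}\newcommand{\GL}{\mathrm{GL}}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ev}{ev}\DeclareMathOperator{\Spf}{Spf}
\DeclareMathOperator{\Spa}{Spa}

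\title{Exotic Picard groups of $K(n)$-local spectra\\via the two towers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent At every height $h$ and every prime $p\geq5$, we show that the $K(h)$-local category has exotic invertible objects precisely when $2p-2\leq(h-1)^2$. In particular $\kappa_3=0$ at the prime five, and exotic elements occur at heights not divisible by $p-1$. For $p>h+1$ we evaluate the first exotic row of the Picard spectral sequence, which turns out to be the cohomology of $U(h-1)$. When also $4p-3>h^2$, this determines the whole Picard group. The upper bound comes from integral $p$-adic Hodge theory on the Lubin--Tate and Drinfeld towers, and the exotic elements come from the $J$-homomorphism.
\end{abstract}

\tableofcontents

\section{Introduction}

The group $\Pic_h$ of invertible $K(h)$-local spectra was introduced by Hopkins, Mahowald and Sadofsky \cite{HMS}, who used Morava E-theory to compare it with an algebraic approximation. That approximation is now understood: for $p$ odd and $h\geq2$, Barthel, Schlank, Stapleton and Weinstein \cite{BSSW2} obtain an exact sequence
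\begin{equation}\label{eq:bssw}
0\to\kappa_h\to\Pic_h\to\Z_p^2\times\Z/(2p^h-2)\to0.
\end{equation}
Much less is known about the \emph{exotic} Picard group $\kappa_h$. It vanishes if $p-1\nmid h$ and $2p-1>h^2$ \cite{HMS}, and it is nonzero if $p=2$ \cite{HLS} or $h=p-1$ \cite{GHMR,BGHS}. As far as we know, no exotic element has been found with $p-1\nmid h$, and no vanishing has been proved beyond the bound of \cite{HMS}. The first case beyond that bound is $\kappa_3$ at $p=5$, which was studied in \cite{CZ} and left open.

Our starting point is the following descent theorem, in which $\E$ is Morava E-theory and $\G$ the extended Morava stabiliser group.

\begin{known}[{\cite[Theorems A and E]{Mor}}]
There is a hypercomplete sheaf $\pic(\mathcal E)$ of connective spectra on the pro\'etale site of $\G$, whose descent spectral sequence is
\begin{equation}\label{eq:ss}
E_2^{s,t}=H^s(\G,\pi_t\pic(\E))\Longrightarrow\pi_{t-s}\pic(\mathcal Sp_{K(h)}).
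\end{equation}
The group $\kappa_h$ is the part of the $0$-stem in filtration at least two.
\end{known}

The first row that can contribute to $\kappa_h$ is $E_2^{*,2p-1}=H^*(\G,\pi_{2p-2}\E)$, and \cite{Mor} does not evaluate it above height one. By studying this row we obtain our main theorem.

\begin{introthm}\label{A}
Let $p\geq5$. Then $\kappa_h=0$ if and only if $2p-2>(h-1)^2$.
\end{introthm}

The number $(h-1)^2$ appears as the dimension of a unitary group. Write
\[ b(m)=\dim H^{2p-2}(U(m);\F_p) \]
for the number of ways of writing $2p-2$ as a sum of distinct odd numbers less than $2m$.

\begin{introthm}\label{B}
Let $p\geq5$ and $h\geq2$.
\begin{enumerate}
\item The group $\kappa_h$ surjects onto $(\Z/p)^{b(m)}$, where $m=\min(h-1,p-2)$.
\item If $p>h+1$, then in \eqref{eq:ss} we have
\[ E_2^{s,2p-1}\cong H^{s-1}(U(h-1);\F_p) \]
for all $s$, and $E_\infty^{2p-1,2p-1}=E_2^{2p-1,2p-1}$.
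\end{enumerate}
\end{introthm}

\subsubsection*{Picard group computations}
In a range, the later rows contribute nothing.

\begin{introthm}\label{C}
If $h\geq2$, $p>h+1$ and $4p-3>h^2$, then $\kappa_h\cong(\Z/p)^{b(h-1)}$ and
\[ \Pic_h\cong\Z_p^2\times\Z/(2p^h-2)\times(\Z/p)^{b(h-1)}. \]
\end{introthm}

For example, $\kappa_h=0$ for $(h,p)=(3,5),(4,7),(5,11)$, and whenever $2p-1=h^2$; the last statement answers the question of \cite{CZ}. On the other hand $\kappa_5\neq0$ at $p=7$, and $\kappa_6\cong\Z/p$ at $p=11$ and $13$.

Two questions are not settled here. We do not decide whether $\kappa_h$ vanishes when $p=3$ and $h\geq3$; these are now the only undecided cases. When $4p-3\leq h^2$, we obtain only a lower bound for the order of $\kappa_h$.

\subsubsection*{Methods}
For the upper bound, we map the cohomology of $\pi_{2p-2}\E$ to the cohomology of a local system on the generic fibre of Lubin--Tate space. This map has a left inverse up to the factor $(\zeta_p-1)^{p-2}$, which is just small enough to be nonzero modulo $p$. The isomorphism between the Lubin--Tate and Drinfeld towers then turns the problem into one about $\GL_h(\Z_p)$.

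For the lower bound, we attach characteristic classes $y_i$ of degree $2i-1$ to the Dieudonn\'e module of the Honda formal group. We show that $\alpha_1y_1\cdots y_m\neq0$ by restricting to the ordinary locus. The $y_i$ come from the algebraic K-theory of a $p$-adic ring, and therefore lift to topological K-theory. The $J$-homomorphism converts their products into exotic invertible spectra.

\subsection{Outline}
Section \ref{sec:upper} proves the upper bound and Section \ref{sec:lower} the lower bound. In Section \ref{sec:pic} we construct exotic elements and deduce the main theorems. The appendix contains the calculations we need in the cohomology of compact subgroups of $\GL_n(\Q_p)$.

\subsection{Relation to other work}
Versions of \eqref{eq:ss} are also due to Heard \cite{Heard} and to Li and Zhang \cite{LZ}. Culver and Zhang \cite{CZ} reduced the vanishing of $\kappa_3$ at $p=5$ to a case of the chromatic vanishing conjecture; we take a different route.

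The use of the two towers in chromatic homotopy theory is due to \cite{BSSW1,BSSW2}, and a characteristic $p$ version is developed in \cite{BM+}. Sections \ref{sec:upper} and \ref{sec:lower} follow these two ideas. The comparison up to a power of $\zeta_p-1$ follows Faltings \cite{Fal} and Fontaine \cite{Fon}, and the appendix follows the method of Dotto and Le Hung \cite{DL}. Spherical representations of $\G$ were used to study exotic elements in \cite{BGHS}. The exterior classes we find fit the pattern of Hopkins' chromatic splitting conjecture. Recent preprints \cite{OAI1,OAI2} treat finite generation of $\pi_*L_{K(h)}S^0$ and a filtered form of chromatic splitting; we use neither.

\subsection{Notation and conventions}
\begin{itemize}
\item We fix $p\geq5$ and $h\geq2$, since $\kappa_1=0$ at odd primes \cite{HMS}. We put $d=h-1$ and $q=2p-2$. All group cohomology is continuous.

\item We work over $k=\overline\F_p$, with Witt vectors $W$. Thus $\G=\Sm\rtimes\widehat\Z$, where $\Sm$ is the automorphism group of the Honda formal group $F_0$. In \cite{Mor} the ground field is $\F_{p^h}$, but hyperdescent is proved there for any descendable profinite Galois extension, so it applies over $k$. By Galois descent, the global sections of $\tau_{\geq2}\pic(\mathcal E)$ and the rows $t\geq2$ of \eqref{eq:ss} are the same for both choices. Likewise $H^*(\Sm,M)=H^*(\G,M)\mathbin{\widehat\otimes}W$ for $M=\pi_t\E$ or $\pi_t\E/p$.

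\item We write $A=\pi_0\E=W[[u_1,\dots,u_d]]$, $\Omega^i=\Omega^i_{A/W}$, and $\mathfrak m$ for the maximal ideal of $A/p$. The universal deformation of $F_0$ is $F$, viewed as a $p$-divisible group. Its module of invariant differentials is $\omega=\pi_2\E$, and its covariant Dieudonn\'e module is $\D$. The element $\alpha_1$ is detected by a class $\alpha_1\in H^1(\G,\pi_q\E)$, whose reduction modulo $p$ is $\bar\alpha_1$.

\item We put $G=\GL_h(\Z_p)$, and let $L=\GL_d(\Z_p)\times\Z_p^\times$ be the block diagonal subgroup.

\item $C$ is a completed algebraic closure of $W[1/p]$. We fix a compatible system $\epsilon=(\zeta_{p^n})$ of roots of unity, suppress Tate twists, and put $\rho=\zeta_p-1$. Cohomology of stacks is v-cohomology, and `almost' refers to the maximal ideal of $\cO_C$.
\end{itemize}

\section{Morava E-theory on the two towers}\label{sec:upper}

This section is devoted to the following bound.

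\begin{thm}\label{upper}
If $p>h+1$, then $\dim_kH^s(\Sm,\pi_q\E/p)\leq\dim H^s(L,\F_p)$ for every $s$.
\end{thm}

\subsection{The two towers}
We first recall three facts, which are valid at all primes. Let $D$ be the generic fibre of $\Spf A$ over $C$, let $T$ be the Tate module of $F$, and let $\mathcal M\to D$ be the $G$-torsor of bases of $T$. Let $V=\Q_p^h$, let $\PP$ be the space of lines in $V_C$, and let $j\colon\cH\hookrightarrow\PP$ be the complement of the rational hyperplanes.

First, the Hodge--Tate sequence
\[ 0\to\Lie F\otimes\cO\to T\otimes\cO\to\omega_{F^\vee}\otimes\cO\to0 \]
is exact, and its first term defines an $\Sm$-torsor $\mathcal M\to\cH$ \cite{SW}. Hence
\[ \X:=[D/\Sm]\simeq[\cH/G], \]
and $T$ corresponds to the standard representation of $G$.

Second, $F$ has a top exterior power, compatible with base change, Tate modules and Dieudonn\'e modules \cite{Hed,BSSW2}. It is of the form $\nu\otimes\mu_{p^\infty}$ for a character $\nu\colon\Sm\to\Z_p^\times$. Together with the Kodaira--Spencer isomorphism $\Omega^1\cong\omega\otimes\omega_{F^\vee}$, this gives
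\begin{equation}\label{eq:det}
\det T\cong\nu,\qquad\Omega^d\cong\omega^h\otimes\nu.
\end{equation}

Third, let $V_i\subset V$ be the span of the first $i$ basis vectors. For $J\subset\{1,\dots,d\}$, let $P_J\subset G$ be the stabiliser of the flag $(V_i)_{i\in J}$. Let $\mathcal C_J$ be the pushforward of $\F_p$ along $G\times^{P_J}\PP(V_{\min J})\to\PP$, with $\min\emptyset=h$. Then Orlik's complex \cite{Orl}
\begin{equation}\label{eq:orlik}
0\to j_!\F_p\to\mathcal C_\emptyset\to\bigoplus_{|J|=1}\mathcal C_J\to\cdots\to\mathcal C_{\{1,\dots,d\}}\to0
\end{equation}
is exact. Indeed, its stalk at $z\notin\cH$ is the augmented cochain complex of the profinite poset of proper rational subspaces containing $z$, and this poset has a least element.

\subsection{A period map in weight $p-1$}
For the rest of the section we assume $p>h+1$, and put
\[ a=p-1-h,\qquad\mathbb L=\Sym^aT^\vee\otimes\nu^{-1},\qquad\sigma=\mathbb L/p. \]
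An $\Sm$-equivariant finite free $A$-module pulls back to a locally free $\cO^+$-module on $\X$, which we denote by the same symbol.

Given an affinoid perfectoid space $\Spa(B,B^+)\to D$, let $I$ be the kernel of $A_{\inf}(B^+)\mathbin{\widehat\otimes}_WA\to B^+$. The modules $I/I^2$ form a sheaf $\mathcal F$ on $\X$, the integral Faltings extension:
\[ 0\to\cO^+\xrightarrow{\ \xi\ }\mathcal F\to\Omega^1\to0. \]
Here $\mu=[\epsilon]-1$ and $\xi=\mu/\varphi^{-1}(\mu)$, so that $\mu=\rho\xi$ in $\mathcal F$.

\begin{lem}\label{HT}
There are maps $s\colon\omega\to T^\vee\otimes\mathcal F$ and $r\colon T^\vee\otimes\cO^+\to\omega$ on $\X$ whose composite $\omega\to\omega\otimes\mathcal F$ is multiplication by $\rho\xi$.
\end{lem}

\begin{proof}
We evaluate Dieudonn\'e crystals \cite{Mes} on the square-zero thickening $P=(A_{\inf}(B^+)\mathbin{\widehat\otimes}A)/I^2$ of $B^+$. A section of $T$ is a map $\Q_p/\Z_p\to F$, and a section of $T^\vee$ is a map $F\to\mu_{p^\infty}$. Functoriality therefore gives
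\[ T\otimes P\xrightarrow{\ X\ }\D\otimes_AP\xrightarrow{\ Y\ }T\otimes P. \]
The composite is the value of the crystal on $\epsilon\colon\Q_p/\Z_p\to\mu_{p^\infty}$. This is $\log[\epsilon]=\mu$ up to a sign, which we absorb into $X$.

Modulo $I$ both maps respect Hodge filtrations, and they induce the Hodge--Tate maps $\bar X\colon T\otimes\cO^+\to\omega_{F^\vee}$ and $\bar Y\colon\Lie F\to T\otimes\cO^+$. In particular, projecting $X$ to the Lie algebra gives a map $X'\colon T\to\Lie F\otimes\mathcal F$.

Let $\tilde\ell\in\D\otimes P$ lift a generator $\ell$ of $\Lie F$. Since $\bar X\bar Y=0$, the element $XY\tilde\ell$ vanishes modulo $I$. The identity $YXY=\mu Y$ then reads $\bar Y(X'\bar Y\ell)=\mu\bar Y\ell$. As $\bar Y$ is locally split injective after inverting $p$, we get $X'\bar Y=\mu$. Take $s$ and $r$ to be the transposes of $X'$ and $\bar Y$.
\end{proof}

For $d\leq w<p$, the complex
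\[ 0\to\cO^+\xrightarrow{\xi^w}\Sym^w\mathcal F\to\Sym^{w-1}\mathcal F\otimes\Omega^1\to\cdots\to\Sym^{w-d}\mathcal F\otimes\Omega^d\to0 \]
is exact, since locally it is the de Rham complex of polynomial forms of total degree at most $w$. It defines a morphism
\[ \delta_w\colon\Sym^{w-d}\mathcal F\otimes\Omega^d\to\cO^+[d]. \]
Multiplication by $\xi$ relates these complexes, so $\delta_w\circ\xi^{w-d}=\delta_d$.

\begin{lem}\label{trace}
Let $\mathcal V$ be an $\Sm$-equivariant finite free $A$-module. There is an almost morphism $\tau$ such that the composite
\[ R\Gamma(\Sm,\mathcal V\otimes\Omega^d\mathbin{\widehat\otimes}\cO_C)\xrightarrow{\delta_d}R\Gamma(\X,\mathcal V)[d]\xrightarrow{\ \tau\ }R\Gamma(\Sm,\mathcal V\otimes\Omega^d\mathbin{\widehat\otimes}\cO_C) \]
is multiplication by $\rho^d$.
\end{lem}

\begin{proof}
Put $t_i=1+u_i$, and let $\tilde D\to D$ be the $\Z_p^d$-torsor extracting all $p$-power roots of the $t_i$. Write $\gamma_1,\dots,\gamma_d$ for the generators of its group, and $\tilde A$ for the $(p,u)$-adic completion of $\cO_C[t_i^{1/p^\infty}]$. For any profinite set $Z$, we claim that $R\Gamma(\tilde D\times Z,\cO^+)$ is almost $C(Z,\tilde A)$.

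To see this, let $v_i=t_i^\flat-1$ and exhaust $\tilde D$ by the affinoid perfectoid polydiscs $|v_i|\leq|p^\flat|^c$, with $c\to0$. Restriction from $c'$ to $c>c'$ multiplies the normalised monomial $v^\alpha$ by $(p^\flat)^{(c-c')|\alpha|}$. Hence the tower of rings $\cO^+/p$ is almost pro-isomorphic to $\{\tilde A/(p,u^n)\}_n$. The latter has surjective transition maps, and the claim follows.

Thus $R\Gamma(D\times Z,\cO^+)$ is almost the Koszul complex of the operators $\gamma_i-1$ on $C(Z,\tilde A)$, which lies in degrees $\leq d$. Decompose $\tilde A$ as the completed sum of the modules $t^\alpha A\mathbin{\widehat\otimes}\cO_C$, for $\alpha\in(\Z[1/p]\cap[0,1))^d$. If $\alpha_i\neq0$, then $\gamma_i-1$ acts on the summand $\alpha$ by a divisor of $\rho$. So $H^d$ is almost the direct sum of $C(Z,A\mathbin{\widehat\otimes}\cO_C)$ and a module killed by $\rho$.

The element $t_i/[t_i^\flat]-1\in\mathcal F$ lifts $d\log t_i$. It is fixed by $\gamma_l$ for $l\neq i$, and $\gamma_i-1$ takes it to $-\rho\xi$. It follows that $\delta_d$ takes $f\,d\log t_1\wedge\dots\wedge d\log t_d$ to $\pm\rho^df$.

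Consequently $\delta_d$ is $\rho^d$ times a unique almost isomorphism
\[ C(Z,\mathcal V\otimes\Omega^d\mathbin{\widehat\otimes}\cO_C)\to H^d(D\times Z,\mathcal V)/\text{torsion}. \]
This statement does not mention coordinates, so for $Z=\Sm^\bullet$ we obtain an almost isomorphism of cosimplicial modules. Define $\tau$ by projecting each $R\Gamma(D\times\Sm^n,\mathcal V)[d]$ to its top cohomology modulo torsion, and totalising.
\end{proof}

\begin{prop}\label{rank}
Suppose that $H^{s+d}(\X,\sigma\otimes\cO^+/p)$ is almost isomorphic to $(\cO_C/p)^n$. Then $\dim_kH^s(\Sm,\omega^{p-1}/p)\leq n$.
\end{prop}

\begin{proof}
Using \eqref{eq:det} and $a+d=p-2$, form
\[ \iota\colon\omega^{p-1}=\omega^a\otimes\nu^{-1}\otimes\Omega^d\xrightarrow{\ s^a\ }\mathbb L\otimes\Sym^a\mathcal F\otimes\Omega^d\xrightarrow{\delta_{p-2}}\mathbb L\otimes\cO^+[d]. \]
By Lemma \ref{HT}, its composite with $\Sym^ar$ is $\rho^a\delta_d$ tensored with $\mathcal V=\omega^a\otimes\nu^{-1}$. By Lemma \ref{trace}, multiplication by $\rho^{p-2}$ on $H^s(\Sm,\omega^{p-1}\mathbin{\widehat\otimes}\cO_C/p)$ therefore factors, as an almost morphism, through $H^{s+d}(\X,\sigma\otimes\cO^+/p)$.

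Suppose that $N\subset H^s(\Sm,\omega^{p-1}/p)$ has dimension $n+1$. It injects into $H^s(\Sm,\omega^{p-1}/(p,\mathfrak m^l))$ for large $l$, so $N\otimes_k\cO_C/p$ injects into $H^s(\Sm,\omega^{p-1}\mathbin{\widehat\otimes}\cO_C/p)$. For every $c$ in the maximal ideal of $\cO_C$, we conclude that multiplication by $c\rho^{p-2}$ on $N\otimes\cO_C/p$ vanishes on the kernel of some linear map to $(\cO_C/p)^n$. Lifting that map to $\cO_C$ shows that its kernel contains a primitive vector. Thus $c\rho^{p-2}\in p\cO_C$ for all such $c$. This is false, as $|\rho|^{p-1}=|p|$.
\end{proof}

\subsection{The Drinfeld side}
By \eqref{eq:det}, the local system $\sigma$ is the representation of $G$ with dual $\sigma^\vee=\Sym^a(\F_p^h)\otimes\det$. Since $p>h+1$, the groups $G$ and $L$ have no $p$-torsion. They are orientable Poincar\'e duality groups at $p$, of dimensions $h^2$ and $h^2-2d$ \cite{Laz}.

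\begin{prop}\label{drinfeld}
The complex $R\Gamma(\X,\sigma\otimes\cO^+/p)$ is almost isomorphic to $R\Gamma(G,\sigma)\otimes\cO_C/p$.
\end{prop}

\begin{proof}
Let $f\colon[\PP/G]\to[\Spa C/G]$ be the projection. We use Mann's Poincar\'e duality \cite[Theorems 1.2.4--1.2.8]{Man}: for a proper smooth map of relative dimension $d$, pushforward of almost $\cO^+/p$-modules has right adjoint $f^*[2d]$. For our $f$ the counit is the trace on $H^{2d}(\PP)$, and the assertion may be checked after pulling back to $\Spa C$. Thus, almost,
\[ R\Gamma(\X,\sigma\otimes\cO^+/p)\simeq R\mathrm{Hom}_G\big(f_*(j_!\F_p\otimes\cO^+/p),\,\sigma\otimes\cO_C/p\big)[-2d], \]
where the homomorphisms are $\cO_C/p$-linear.

By the primitive comparison theorem \cite{Sch}, the cohomology of $\mathcal C_J\otimes\cO^+/p$ on $\PP$ is almost one copy of $C^\infty(G/P_J,\cO_C/p)$ in each degree $2i$ with $0\leq i<\min J$. So \eqref{eq:orlik} gives a filtration of $f_*(j_!\F_p\otimes\cO^+/p)$ with quotients $\pi_i\otimes\cO_C/p[-2i]$, for $0\leq i\leq d$. Here $\pi_i$ is the total complex of the cube
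\[ J\mapsto C^\infty(G/P_J,\F_p),\qquad J\subset\{i+1,\dots,d\}. \]

If $i<d$, we may pair each $J$ not containing $d$ with $J\cup\{d\}$. Lemma \ref{parabolic} and Shapiro's lemma then give $R\Gamma(G,\pi_i\otimes\sigma^\vee)=0$. Poincar\'e duality for $G$ says that
\[ \mathrm{Ext}^n_G(\pi_i,\sigma\otimes\cO_C/p)\cong\mathrm{Hom}\big(H^{h^2-n}(G,\pi_i\otimes\sigma^\vee),\cO_C/p\big), \]
so these quotients contribute nothing. The remaining one is $\pi_d=\F_p$.
\end{proof}

\begin{proof}[Proof (Theorem \ref{upper})]
By Lemma \ref{levi} and duality for $G$ and $L$,
\[ H^{s+d}(G,\sigma)\cong H^{h^2-s-d}(G,\sigma^\vee)^\vee\cong H^{h^2-2d-s}(L,\F_p)^\vee\cong H^s(L,\F_p). \]
Now combine Propositions \ref{rank} and \ref{drinfeld}.
\end{proof}

\section{Characteristic classes and the ordinary locus}\label{sec:lower}

We now allow any $p\geq5$, and put $m=\min(h-1,p-2)$. We will define classes $y_i\in H^{2i-1}(\Sm,k)$ and prove the following.

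\begin{thm}\label{lower}
The class $\bar\alpha_1y_1\cdots y_m\in H^{m^2+1}(\Sm,\pi_q\E/p)$ is nonzero. Hence the classes $\bar\alpha_1y_\Sigma$, where $y_\Sigma=\prod_{i\in\Sigma}y_i$ and $\Sigma\subset\{1,\dots,m\}$, are linearly independent over $k$.
\end{thm}

\subsection{Classes of modules over Witt vectors}\label{sec:classes}
Let $\mathcal G_n$ be the group scheme over $\F_p$ given by $B\mapsto\GL_n(W_2(B))$. Write a point $\tilde g$ lying over $g\in\GL_n(B)$ as
\[ \tilde g=\big(1+\mathsf V\eta(\tilde g)\big)[g], \]
where $\mathsf V$ is the Verschiebung and $[g]$ is the entrywise Teichm\"uller lift. Then $\eta$ is a $1$-cochain with values in the Frobenius twist of the matrix algebra $\mathfrak{gl}_n$. Its coboundary $e=\partial\eta$ is inflated from $\GL_n$. Up to sign, $e$ represents the extension $\mathcal G_n\to\GL_n$, a class familiar from \cite{FS}.

A connected reductive group, or a Borel subgroup of one, has no higher rational cohomology with trivial coefficients \cite[II.4.11]{Jan}. So we may write $\tr(e^i)=\partial c_i$, where the cochain $c_i$ on $\GL_n$ is unique up to coboundaries.

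\begin{defn}
We let $x_i\in H^{2i-1}(\mathcal G_n,\cO)$ be the class of $\tr(\eta e^{i-1})-c_i$. A locally free $W_2(\cO)$-module $M$ on a ringed topos of characteristic $p$ thus has natural classes $x_i(M)\in H^{2i-1}(\cO)$.
\end{defn}

The same vanishing theorem for $\GL_n\times\GL_{n'}$ shows that
\[ x_i(M\oplus M')=x_i(M)+x_i(M'). \]
In rank one $e=0$. Then $x_i=0$ for $i\geq2$, and $x_1$ restricts to a generator $\lambda$ of $H^1(\Z_p^\times,\F_p)$.

Let $W_0=W(\F_{p^h})$, and let $\D_0$ be the Dieudonn\'e module of $F_0$ over $W_0$, on which $\Sm$ acts linearly. We define
\[ y_i=x_i(\D_0/p^2). \]
Evaluating the crystal of $F$ on $W_2(A/p)$ also gives classes $\tilde y_i\in H^{2i-1}(\Sm,A/p)$, which reduce to the $y_i$ modulo $\mathfrak m$. As $A/p=k\oplus\mathfrak m$ equivariantly, we have
\begin{equation}\label{eq:error}
\tilde y_1\cdots\tilde y_m=y_1\cdots y_m+z,\qquad z\in H^{m^2}(\Sm,\mathfrak m).
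\end{equation}

\subsection{The ordinary locus}
The sheaves $\cO^{\flat+}\subset\cO^\flat$ are the tilted structure sheaves.

\begin{lem}\label{ordinary}
There is a morphism $g\colon([\cH/L],\cO^{\flat+})\to[\Spf(A/p)/\Sm]$ over $B\Sm$ such that $g^*v_1$ is invertible over $\cO^\flat$. In cohomology with coefficients in $\cO^\flat$ we have $g^*\tilde y_i=x_i(T/p^2)$, and $g^*(v_1^{-1}\bar\alpha_1)$ is a nonzero multiple of the class $\lambda$ from the second factor of $L$.
\end{lem}

\begin{proof}
Let $\tilde F_0$ be the universal cover of $F_0$. We use Weinstein's description \cite[\S2]{Wei} of the formal Lubin--Tate space with infinite Drinfeld level structure. It is equivariantly the fibre product of the determinant $\tilde F_0^h\to\widetilde{\wedge^hF_0}$ with the corresponding space at height one. The determinant vanishes on tuples $(X_1,\dots,X_d,0)$, as does the tautological section at the closed point of the height one space. So in characteristic $p$, any such tuple is the Drinfeld basis of a canonical deformation $F'$ of $F_0$. This construction is equivariant for $\Sm\times L$.

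A point $\Spa(B,B^+)\to\mathcal M$ gives elements
\[ X_1,\dots,X_h\in\tilde F_0(B^+/p)=\tilde F_0(B^{\flat+}), \]
which are linearly independent at every geometric point. Replacing $X_h$ by zero, we obtain a deformation $F'$ over $B^{\flat+}$. This defines $g$, since $[\cH/L]=[\mathcal M/(\Sm\times L)]$.

The sections $X_1,\dots,X_d$ generate the Tate module $T'$ of $F'$ over $B^\flat$ and are independent. Hence $F'$ is ordinary there, and $v_1$ is invertible. As $B^\flat$ is perfect, there is a canonical splitting
\[ F'\cong(T'\otimes\Q_p/\Z_p)\oplus(\chi\otimes\mu_{p^\infty}), \]
with $\chi$ a local system of rank one. Taking top exterior powers gives $\chi\otimes\det T'\cong\nu\cong\det T$. Thus $\chi$ is the second projection of $L$, and $T'\oplus\chi\cong T$. It follows that the crystal of $F'$ has value $T\otimes W_2(\cO^\flat)$, which identifies $g^*\tilde y_i$.

Finally, $v_1^{-1}\bar\alpha_1$ is pulled back from the height one stratum $B\Z_p^\times$ of the moduli stack of formal groups in characteristic $p$. There it is the class of the homomorphism $u\mapsto(u^{p-1}-1)/p$, up to a unit.
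\end{proof}

When $d\geq p-1$, the Galois weights in the cohomology of $\cH$ are no longer distinct modulo $p-1$. We therefore cut $\cH$ down to dimension $m$.

Write $V=V_m\oplus V'$ using the standard basis. Choose a line $\ell\subset V'\otimes W[1/p]$ lying in no proper rational subspace of $V'$, and put
\[ \PP'=\PP(V_m\oplus\ell)\cong\PP^m,\qquad Y=\PP'\cap\cH. \]
These are stable under $L'=\GL_m(\Z_p)\times\Z_p^\times\subset L$, where $\Z_p^\times$ acts on $V'$ by scalars. Let $\theta\in H^2([\PP'/L'],\F_p)$ be the Chern class of $\cO(1)$.

\begin{lem}\label{support}
For some $L'$-stable quasicompact open subspace $j'\colon Y'\hookrightarrow\PP'$ contained in $Y$, the class $\theta^m$ lifts to $H^{2m}([\PP'/L'],j'_!\F_p)$.
\end{lem}

\begin{proof}
Choose $\gamma\in\mathrm{Gal}(C/W[1/p])$ acting on $\mu_p$ by a generator $u$ of $\F_p^\times$. Then $\gamma\theta^m=u^{-m}\theta^m$.

Restrict \eqref{eq:orlik} to $\PP'$. This resolves the constant sheaf on $\PP'\setminus Y$ by the sheaves $\mathcal C_J$ with $J\neq\emptyset$. By proper base change, $H^*(\PP',\mathcal C_J)$ consists of the sections of a sheaf on the profinite set $G/P_J$. Its stalks are the cohomology groups of intersections of $\PP'$ with proper rational subspaces. By the choice of $\ell$, these intersections are linear spaces of dimension less than $m$. Hence $\prod_{0\leq i<m}(\gamma-u^{-i})$ acts nilpotently on the $L'$-equivariant cohomology of $\PP'\setminus Y$.

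Since $m\leq p-2$, the element $u^{-m}$ is not among the $u^{-i}$. So $\theta^m$ restricts to zero on $\PP'\setminus Y$, and lifts to the cohomology of the extension by zero from $Y$. That sheaf is the filtered colimit of the $j'_!\F_p$, and cohomology on $[\PP'/L']$ commutes with this colimit.
\end{proof}

\begin{proof}[Proof (Theorem \ref{lower})]
Put $n=m^2+1=\dim L'$. By additivity and Lemma \ref{top}, the class
\[ c=\lambda\,x_1(T/p^2)\cdots x_m(T/p^2) \]
generates $H^n(L',\F_p)$. So $c\theta^m$ generates $H^{n+2m}([\PP'/L'],\F_p)$. By the primitive comparison theorem, it almost freely generates $H^{n+2m}([\PP'/L'],\cO^{\flat+})$ over $\cO_C^\flat$. Multiplication by the lift of Lemma \ref{support} therefore gives a linear form
\[ \phi\colon H^n([Y'/L'],\cO^\flat)\to C^\flat \]
with $\phi(c)=1$, which takes classes with coefficients in $\cO^{\flat+}$ into $\cO_C^\flat$.

Suppose that $\bar\alpha_1y_1\cdots y_m=0$. Then \eqref{eq:error} and Lemma \ref{ordinary} give $c=\lambda\,g^*z$ in $H^n([Y'/L'],\cO^\flat)$. As $Y'$ is quasicompact, $g$ carries $\mathfrak m$ into $\varpi\cO^{\flat+}$ on $Y'$ for some pseudouniformiser $\varpi\in C^\flat$. Hence $1=\phi(c)\in\varpi\cO_C^\flat$, a contradiction.

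For the last statement, take a nontrivial linear relation and a minimal $\Sigma$ occurring in it. The $y_i$ have odd degree, so multiplying by the complementary product leaves a nonzero multiple of $\bar\alpha_1y_1\cdots y_m$, which cannot vanish.
\end{proof}

\section{Picard group computations}\label{sec:pic}

It remains to turn the classes of Theorem \ref{lower} into invertible spectra. For a profinite group $\Gamma$, write $ku^*(\Gamma)$ for the cohomology of its pro\'etale site with coefficients in the $p$-completion of the constant sheaf $ku$. This has a ring map to $H^*(\Gamma,\Z_p)$.

\subsection{Lifting to K-theory}

\begin{lem}\label{ku}
For $i\leq p-2$, the class $y_i$ is a $k$-linear combination of images of classes in $ku^{2i-1}(\G)$.
\end{lem}

\begin{proof}
Let $X$ and $X_n$ be the $p$-completions of $B\GL(W_0)^+$ and $B\GL(W_0/p^n)^+$. By \cite{HM} we have $X\simeq\lim X_n$. By \cite{BoM,HM}, after $p$-completion,
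\[ \Z\times X\simeq F\psi\times BF\psi\times SU\times U^{h-1}. \]
Here $F\psi$ is the fibre of $\psi^u-1\colon\Z\times BU\to BU$, for $u$ a topological generator of $\Z_p^\times$.

The first nonzero higher homotopy group of $F\psi$ is in degree $2p-3$. So in degrees $\leq2p-4$, the space $X$ has the mod $p$ cohomology of $S^1\times SU\times U^{h-1}$. This product has torsion-free cohomology, so its Atiyah--Hirzebruch spectral sequence collapses. Hence every mod $p$ class on $X$ in these degrees lifts to $p$-complete connective K-theory.

The groups $\pi_lX_n$ are finite, and their limit $\pi_lX$ is finitely generated over $\Z_p$. It follows that $\operatorname{colim}H^*(X_n,\F_p)\cong H^*(X,\F_p)$. The map of pro-spaces $B\Sm\to\{X_n\}$ classifying $\D_0$ therefore induces a map $(ku^\wedge_p)^*(X)\to ku^*(\Sm)$. By additivity, $x_i$ extends to a class on $X_2$, and this class pulls back to $y_i$. This proves the lemma with $\Sm$ in place of $\G$.

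Since $\G/\Sm=\widehat\Z$ has cohomological dimension one, it remains to see that classes pulled back from $X$ are invariant under Frobenius. Frobenius acts on $\Sm$ by conjugation with a uniformiser $\Pi$ of $\mathrm{End}(F_0)$, so it is enough to show that $\D_0$ and $\Pi\D_0$ define homotopic maps. By additivity of K-theory, it suffices that they have the same class in the Grothendieck group of continuous $W_0$-lattices with $\Sm$-action.

The quotient $\D_0/\Pi\D_0$ is a character with values in $\F_{p^h}^\times$. Let $N$ be its Teichm\"uller lift, and let $Q$ be the fibre product of $\D_0$ and $N$ over it. The exact sequences
\[ 0\to pN\to Q\to\D_0\to0,\qquad0\to\Pi\D_0\to Q\to N\to0 \]
give $[\D_0]=[\Pi\D_0]$.
\end{proof}

\subsection{The $J$-homomorphism}
The centre $\Z_p^\times\subset\Sm$ acts on $\pi_{2t}\E$ with weight $\pm t$, and acts trivially on cohomology. So $H^*(\G,\pi_t\E)=0$ unless $q\mid t$, and $H^*(\G,\pi_q\E)$ is killed by $p$.

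In \eqref{eq:ss}, the rows $2\leq t\leq q$ therefore vanish. The group $E_2^{0,1}=\Z_p^\times$ consists of permanent cycles, represented by units of the $p$-complete sphere. Thus $E_2^{q+1,q+1}$ receives no differential, and we obtain a homomorphism
\[ \ev\colon\kappa_h\to H^{q+1}(\G,\pi_q\E) \]
with image $E_\infty^{q+1,q+1}$. The next possible contribution to $\kappa_h$ is in filtration $2q+1$. If $p>h+1$, then $\Sm$ has cohomological dimension $h^2$, and hence
\begin{equation}\label{eq:inj}
\ev\text{ is injective if }p>h+1\text{ and }4p-3>h^2;
\end{equation}
see also \cite{CZ}.

\begin{prop}\label{J}
If $x\in H^q(\G,\Z_p)$ lifts to $ku^q(\G)$, then $\alpha_1x$ lies in the image of $\ev$.
\end{prop}

\begin{proof}
Let $\mathcal E$ be the sheaf of Morava E-theory. The complex $J$-homomorphism and the unit of $\mathcal E$ give maps of sheaves
\[ \Sigma^qku=\tau_{\geq q}ku\to\tau_{\geq q}\Sigma\mathfrak{gl}_1(S^0)\to\tau_{\geq q}\pic(\mathcal E), \]
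where the first two sheaves are constant. The target is $p$-complete, and equals $\tau_{\geq q+1}\pic(\mathcal E)$ since $\E$ is even. Completing and taking global sections, we obtain a map $J\colon ku^q(\G)\to\kappa_h$.

The composite $\ev\circ J$ is induced by the truncation of this map to degrees $\leq q+1$, which is a map $\Sigma^q\Z\to\Sigma^{q+1}\pi_q\mathcal E$. A map of degree one between sheaves in the heart is an extension of abelian sheaves. It is therefore multiplication by a class $\beta\in H^1(\G,\pi_q\E)$.

Evaluating on the generator of $\pi_qku$ shows that $\beta$ detects the image of this generator in $\pi_q\pic(\mathcal Sp_{K(h)})=\pi_{q-1}L_{K(h)}S^0$. That image is a unit multiple of $\alpha_1$ \cite{Ada}. The identity components of $\GL_1(\mathcal E)$ and $\Omega^\infty\mathcal E$ agree as sheaves of pointed spaces, so we may identify $\beta$ in the descent spectral sequence for $\mathcal E$. This is the $K(h)$-local $\E$-Adams spectral sequence \cite{Mor}, so $\beta$ is a unit multiple of $\alpha_1$.
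\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof (Theorem \ref{B})]
By Lemma \ref{ku}, each $y_\Sigma$ with $\Sigma\subset\{1,\dots,m\}$ is a $k$-linear combination of images of classes in $ku^*(\G)$. By Proposition \ref{J}, the $k$-span of the reduction of $\operatorname{im}(\ev)$ modulo $p$ contains $\bar\alpha_1y_\Sigma$ whenever $y_\Sigma$ has degree $q$. There are $b(m)$ such classes, and they are independent by Theorem \ref{lower}. As $\operatorname{im}(\ev)$ is an $\F_p$-vector space, this proves the first part.

Now let $p>h+1$, so that $m=d$. By \cite[Theorem 1.1]{DL}, the ring $H^*(\GL_d(\Z_p),\F_p)$ is exterior on generators of degrees $1,3,\dots,2d-1$. Theorem \ref{upper} thus bounds the total dimension of $H^*(\Sm,\pi_q\E/p)$ by $2^{d+1}$. Since $p$ kills $H^*(\Sm,\pi_q\E)$, there are exact sequences
\[ 0\to H^s(\Sm,\pi_q\E)\to H^s(\Sm,\pi_q\E/p)\to H^{s+1}(\Sm,\pi_q\E)\to0. \]
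So $H^*(\Sm,\pi_q\E)$ has total dimension at most $2^d$. The $y_\Sigma$ lift to $W$-coefficients by Lemma \ref{ku}, so this subspace contains the $2^d$ independent classes $\bar\alpha_1y_\Sigma$. They therefore form a basis. Galois descent gives
\[ H^s(\G,\pi_q\E)\cong H^{s-1}(U(d);\F_p). \]
For $s=q+1$ this group has dimension $b(d)$, so $\ev$ is surjective by the first paragraph.
\end{proof}

\begin{proof}[Proof (Theorem \ref{C})]
Theorem \ref{B} and \eqref{eq:inj} give $\kappa_h\cong(\Z/p)^{b(h-1)}$. The sequence \eqref{eq:bssw} splits, because $\mathrm{Ext}(\Z_p,\Z/p)=0$ and $2p^h-2$ is prime to $p$.
\end{proof}

\begin{proof}[Proof (Theorem \ref{A})]
Suppose that $q>(h-1)^2$. Then $p>h+1$ and $2q+1>h^2$. For $h\leq3$ this follows from $p\geq5$, and for $h\geq4$ from the inequalities $(h-1)^2>2h$ and $2(h-1)^2>h^2$. Since $b(h-1)=0$, Theorem \ref{C} gives $\kappa_h=0$.

Suppose instead that $q\leq(h-1)^2$. As $p\geq5$ we also have $q\leq(p-2)^2$, so $q\leq m^2$. An induction on $m$ shows that every integer in $[0,m^2]$, other than $2$ and $m^2-2$, is a sum of distinct odd numbers less than $2m$. We have $q\neq2$, and $q\neq m^2-2$ because $2p$ is not a square. Thus $b(m)>0$, and $\kappa_h\neq0$ by Theorem \ref{B}.
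\end{proof}

\appendix
\section{Appendix: Cohomology of compact subgroups of $\GL_n$}

Let $n\leq p-2$, and let $U\subset\GL_n(\Z_p)$ be the group of matrices that are upper unitriangular modulo $p$. It is a $p$-valued group \cite{LS}, with ordered basis
\[ g_{rs}=1+E_{rs}\quad(r<s),\qquad g_{rs}=1+pE_{rs}\quad(r\geq s). \]
These have valuations $(s-r)/n$ and $1+(s-r)/n$ respectively. The graded ring of $\F_p[[U]]$ is the enveloping algebra of a Lie algebra $\mathfrak u$ with basis $X_{rs}$ \cite{Laz}. The bracket of two basis elements is given by the usual matrix formula if their valuations sum to at most one, and is zero otherwise.

Let $U'$ be the intersection of $U$ with a parabolic subgroup containing the diagonal torus. Its Lie algebra $\mathfrak u'$ is spanned by the $X_{rs}$ at the positions allowed by that parabolic. Let $M$ be a module built from $\F_p^n$ by tensor operations, filtered so that $E_{rs}$ has degree $(s-r)/n$. Filtering the bar complex gives a natural, multiplicative, convergent spectral sequence \cite{Sor}
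\begin{equation}\label{eq:laz}
H^*(\mathfrak u',\operatorname{gr}M)\Longrightarrow H^*(U',M).
\end{equation}

\subsection{Parabolic subgroups}
Here $n=h$ and $p>h+1$. Recall that $\sigma^\vee=\Sym^a(\F_p^h)\otimes\det$, with $a=p-1-h$.

\begin{lem}\label{parabolic}
For $J\subset\{1,\dots,d-1\}$, restriction is an isomorphism
\[ H^*(P_J,\sigma^\vee)\cong H^*(P_{J\cup\{d\}},\sigma^\vee). \]
\end{lem}

\begin{proof}
We must show that $\sigma^\vee\to C^\infty(P_J/P_{J\cup\{d\}})\otimes\sigma^\vee$ is an isomorphism on $P_J$-cohomology. It is enough to check this on the subgroup $I_J=(U\cap P_J)\rtimes\mu_{p-1}^h$, whose index is prime to $p$.

The set $P_J/P_{J\cup\{d\}}$ consists of the hyperplanes containing $V_{\max J}$, where $\max\emptyset=0$. Its $I_J$-orbits are open, and are represented by the $i$-th coordinate hyperplanes for $i>\max J$. Writing $I_J^{(i)}$ for their stabilisers, we must show that
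\begin{equation}\label{eq:res}
H^*(I_J,\sigma^\vee)\to\bigoplus_{i>\max J}H^*(I_J^{(i)},\sigma^\vee)
\end{equation}
is an isomorphism. The Lie algebra of $I_J^{(i)}$ is obtained from that of $I_J$ by omitting the $X_{is}$ with $s\neq i$.

Consider a monomial in the Chevalley--Eilenberg complex $\wedge^*\mathfrak u'^\vee\otimes\sigma^\vee$ of any of these groups. The coordinates of its weight lie between $1-d$ and $d+a+1=p-1$, and their sum is $p-1$. So if the monomial is fixed by $\mu_{p-1}^h$, one coordinate equals $p-1$ and the others vanish. If this is the $i$-th coordinate, the monomial must contain every $X_{ri}^\vee$ with $r\neq i$, and no $X_{is}^\vee$ with $s\neq i$. Call such a monomial one of type $i$.

For $I_J$, type $i$ can occur only if $i>\max J$. For $I_J^{(i)}$, only type $i$ occurs, and the monomials of this type are the same as for $I_J$. A monomial of type $i'\neq i$ contains $X_{ii'}^\vee$, and so restricts to zero on $I_J^{(i)}$. The restriction maps are therefore jointly bijective on invariant cochains. By \eqref{eq:laz}, the map \eqref{eq:res} is an isomorphism.
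\end{proof}

\begin{lem}\label{levi}
We have $H^s(G,\sigma^\vee)\cong H^{s-d}(L,\F_p)$.
\end{lem}

\begin{proof}
By Lemma \ref{parabolic} we may replace $G$ by $P_{\{d\}}=L\ltimes N$, where $N\cong\Z_p^d$. The central subgroup $1\times\mu_{p-1}$ of $L$ acts on $\wedge^lN^\vee\otimes\sigma^\vee$ with weights between $l+1$ and $l+a+1$. These are divisible by $p-1$ only on a single line, in degree $l=d$. This line is $H^d(N,\chi^a\otimes\det)$, where $\chi$ is the second projection of $L$. The group $L$ acts on it by $\chi^{a+h}=\chi^{p-1}$, which is trivial modulo $p$. The Hochschild--Serre spectral sequence now gives the result.
\end{proof}

\subsection{The top class}

\begin{lem}\label{top}
For $n\leq p-2$, the product $x_1\cdots x_n$ is nonzero in $H^{n^2}(\GL_n(\Z_p),\F_p)$.
\end{lem}

\begin{proof}
We restrict to $U$, and use the cochains of Section \ref{sec:classes}. Let $\mathfrak n\subset\mathfrak b$ be the strictly upper triangular and the upper triangular matrices. On the Borel subgroup, $e$ takes values in $\mathfrak n$. So $\tr(e^i)=0$ there, and $c_i$ is a cocycle, hence a coboundary. Thus $x_i$ is represented on $U$ by $\tr(\eta e^{i-1})$.

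Write $\eta=\eta_-+\eta_+$, where $\eta_-$ is strictly lower triangular and $\eta_+$ takes values in $\mathfrak b$. Let $\tau_l$ be the diagonal entries of $\eta_+$, and put $t_l=-\partial\tau_l$. Then $e_-=\partial\eta_-=e-\partial\eta_+$ takes values in $\mathfrak b$, with diagonal entries $t_l$.

For $i\geq2$, the cochain $\beta=\sum_{r+s=i-2}e^r\eta_+e_-^s$ satisfies $\partial\beta=e^{i-1}-e_-^{i-1}$. Since $\tr(\mathfrak b\mathfrak n)=0$, we find
\begin{equation}\label{eq:cs}
\tr(\eta e^{i-1})+\partial\tr(\eta_-\beta)=\tr(\eta_-e_-^{i-1})+\sum_lt_l\tau_lt_l^{i-2}.
\end{equation}
Also $x_1$ is represented by $\sum_l\tau_l$.

Modulo $\mathfrak n$, the cochain $\eta$ is a cocycle. It takes $g_{rs}$ to $E_{rs}$ if $r\geq s$, and to zero otherwise. So it lowers filtration by at most one, with symbol $\sum_{r\geq s}X_{rs}^\vee\otimes E_{rs}$. We may therefore compute the symbol of $x_1\cdots x_n$ in \eqref{eq:laz} by reading \eqref{eq:cs} in $\wedge^*\mathfrak u^\vee$. There
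\[ \tau_l=X_{ll}^\vee,\qquad t_l=\sum_{s\neq l}z_{ls},\qquad z_{ls}=X_{ls}^\vee\wedge X_{sl}^\vee=-z_{sl}. \]
The $X_{ll}$ are central, so $\tr(\eta_-e_-^{i-1})$ involves no $\tau_l$. A nonzero cochain of top degree involves all $n$ of them, so the symbol is
\[ \prod_{i=1}^n\sum_l\tau_lt_l^{i-1}=\pm\tau_1\cdots\tau_n\prod_{l<s}(t_l-t_s). \]

The $z_{ls}$ commute and square to zero, so
\[ t_1^{n-1}t_2^{n-2}\cdots t_{n-1}=1!\,2!\cdots(n-1)!\prod_{l<s}z_{ls}. \]
Permuting the indices multiplies the right-hand side by the sign of the permutation. Hence the $n!$ terms of the Vandermonde determinant contribute equally, and the symbol is $\pm1!\,2!\cdots n!$ times the top exterior monomial. This generates $H^{n^2}(\mathfrak u,\F_p)$. It is not hit by a differential, because $H^{n^2}(U,\F_p)\neq0$ by Poincar\'e duality \cite{Laz}.
\end{proof}

\end{document}
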